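\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\ind}[1]{\mathbf 1\{#1\}}
\newcommand{\lc}{\lambda_{\rm c}}
\newcommand{\hD}{\hat D}
\newcommand{\htau}{\hat\tau}
\newcommand{\hPi}{\hat\Pi}
\newcommand{\bx}{\mathbf x}
\newcommand{\bu}{\mathbf u}
\newcommand{\bv}{\mathbf v}
\newcommand{\cN}{\mathcal N}

\title{Mean-field behaviour and convergence to super-Brownian motion\\
for nearest-neighbour oriented percolation\\ above the upper critical dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
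We consider nearest-neighbour oriented bond percolation in $d+1$ dimensions, on the body-centred cubic lattice with $d\ge5$ and on $\Z^d\times\Z_+$ with $d\ge6$. We prove the infrared bound and the triangle condition, so that the exponents $\beta,\gamma,\delta$ take their mean-field values. We also prove that all critical $r$-point functions converge to the moment measures of the canonical measure of super-Brownian motion. On the body-centred cubic lattice this covers every dimension above the upper critical dimension $4$. Previously the triangle condition was known on that lattice for $d\ge9$, and convergence of the $r$-point functions was known for sufficiently spread-out models.

The proof uses a lace expansion along the lexicographically least occupied path, for a random ordering of the bonds. Its coefficients are bounded by a single ladder diagram with a factor $1/2$ per loop. The only numerical input is the first ten return probabilities of a random walk. The higher-point functions are treated by a martingale argument and need no expansion of their own.
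\end{abstract}

\section{Introduction and results}

\subsection{Introduction}

Oriented percolation describes an infection that spreads in discrete time: each infected site independently infects each of its neighbours for the next generation, with probability $p$. It is the discrete-time version of the contact process. Obukhov \cite{Obu} predicted that its upper critical dimension is $4$, so that for every spatial dimension $d\ge5$ the critical model should behave like critical branching random walk. Hyperscaling inequalities show that it cannot do so for $d<4$ \cite{Sak02}.

Proofs of this prediction have needed a large parameter. Nguyen and Yang \cite{NY93,NY95} established the triangle condition and Gaussian behaviour of the two-point function when $d$ is sufficiently large, or when $d>4$ and the range $L$ is sufficiently large. For $d>4$ and $L\gg1$, van der Hofstad and Slade \cite{HSl} showed that the $r$-point functions converge to those of super-Brownian motion (SBM). Van der Hofstad and Sakai \cite{HSa04,HSa08} extended this to the contact process. The spread-out models stand in for the nearest-neighbour ones, to which they are linked only by the unproved hypothesis of universality.

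For nearest-neighbour oriented percolation, the best explicit result we know is due to Chen, Handa and Kamijima \cite{CHK}, who proved the infrared bound on the body-centred cubic (BCC) lattice for $d\ge9$. For comparison, Hara and Slade \cite{HS92} reached the optimal range $d\ge5$ for self-avoiding walk, while for unoriented percolation on $\Z^d$ the published range is $d\ge11$ rather than $d\ge7$ \cite{FH}. See \cite{BR,DMPS} for other recent approaches to high-dimensional models.

In this paper we prove the prediction on the BCC lattice for all $d\ge5$. To our knowledge, this is the first nearest-neighbour percolation model shown to be mean-field in every dimension above its upper critical dimension. The argument has three ingredients.
\begin{enumerate}
\item We expand along one distinguished occupied path instead of along the pivotal bonds. This gives one diagram at each order, and each of its loops carries a factor $1/2$.
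\item We keep the signs of the even-order terms, and use that the spatial and temporal errors are orthogonal in Fourier space. The resulting bootstrap can be checked with a pocket calculator.
\item We deduce the $r$-point asymptotics from an asymptotic formula for connections between two finite sets, by a martingale computation.
\end{enumerate}
The algebra of laces is that of Brydges and Spencer \cite{BS}, and the continuity argument is the usual one \cite{Sla}. Singling out a path by ordering the bonds is familiar from the Ising model \cite{Aiz,Sak07}. The factor $1/2$ at first order appears in the formula for the critical point in \cite{HSa05}. Martingales were used to identify SBM limits of long-range contact processes in \cite{DP}.

\subsection{Main results}

Let $\cN$ be one of the two sets
\[
\cN=\{\pm e_1,\dots,\pm e_d\}\quad\text{(hypercubic)},\qquad \cN=\{-1,1\}^d\quad\text{(BCC)}.
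\]
Put $\Omega=|\cN|$ and $D(x)=\ind{x\in\cN}/\Omega$. Let $\sigma^2=\sum_x|x|^2D(x)$, which equals $1$ in the first case and $d$ in the second. Each bond $((x,n),(x+e,n+1))$ with $e\in\cN$ is occupied independently with probability $p=\lambda/\Omega$. Let $\xi_n$ be the set of $x$ such that an occupied oriented path joins $(0,0)$ to $(x,n)$, and let $|C|=\sum_n|\xi_n|$. We define
\[
\tau_n(x)=\PP(x\in\xi_n),\qquad \chi_n=\sum_x\tau_n(x),\qquad \chi=\sum_n\chi_n .
\]
There is a critical value $\lc$ such that $\chi<\infty$ exactly when $\lambda<\lc$, and $\PP(|C|=\infty)>0$ when $\lambda>\lc$. Moreover, $\chi\uparrow\infty$ as $\lambda\uparrow\lc$ \cite{AB,AN}.

For a function $f$ on space-time we write $\hat f_n(k)=\sum_xf_n(x)e^{ik\cdot x}$ and $\hat f(k,z)=\sum_n\hat f_n(k)z^n$. Space-time points are bold, $\star$ is space-time convolution and $*$ is spatial convolution. The \emph{triangle condition} states that, at $\lambda=\lc$, the function $\sum_{\bu}(\tau\star\tau)(\bu)\tau(\bu-\bx)$ is finite and tends to $0$ as $\bx\to\infty$.

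Throughout the paper we assume that
\begin{equation}\label{dims}
\text{the lattice is BCC and $d\ge5$,\quad or\quad the lattice is hypercubic and $d\ge6$.}
\end{equation}

\begin{theorem}[Infrared bound]\label{thm:IR}
Under \eqref{dims}, we have $1<\lc\le1.0166$. For $\lambda\in[1,\lc)$, $k\in[-\pi,\pi]^d$ and $|z|=1$,
\[
\lambda|\htau(k,z)|\le\frac{1.2}{|1-z\hD(k)|}.
\]
The triangle condition holds.
\end{theorem}

\subsection{The $r$-point functions}

For $r\ge2$ let $\tau^{(r)}_{\vec n}(\vec x)=\PP(x_i\in\xi_{n_i}\text{ for }i=1,\dots,r-1)$, and let $\htau^{(r)}_{\vec n}(\vec k)$ be its spatial Fourier transform. The Fourier transforms of the moment measures of the canonical measure of SBM are given by $\hat M^{(1)}_t(k)=e^{-|k|^2t/2d}$ and
\begin{equation}\label{SBM}
\hat M^{(l)}_{\vec t}(\vec k)=\int_0^{\min_it_i}ds\,\hat M^{(1)}_s(k_1+\dots+k_l)\sum_{\emptyset\ne I\subset\{2,\dots,l\}}\hat M^{(|I|)}_{\vec t_I-s}(\vec k_I)\,\hat M^{(l-|I|)}_{\vec t_{I^c}-s}(\vec k_{I^c});
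\end{equation}
see \cite{HSl,HSa08}.

\begin{theorem}[Convergence of the $r$-point functions]\label{thm:rpt}
Assume \eqref{dims} and let $\lambda=\lc$. There are $A,v,V\in(0,\infty)$ such that, for all $r\ge2$, $\vec t\in(0,\infty)^{r-1}$ and $\vec k\in\R^{d(r-1)}$,
\[
\htau^{(r)}_{\lfloor n\vec t\rfloor}\Big(\tfrac{\vec k}{\sqrt{v\sigma^2n}}\Big)=A(A^2Vn)^{r-2}\Big(\hat M^{(r-1)}_{\vec t}(\vec k)+o(1)\Big)\qquad(n\to\infty).
\]
\end{theorem}

\begin{cor}\label{cor}
Under \eqref{dims}, $\chi\asymp(\lc-\lambda)^{-1}$ as $\lambda\uparrow\lc$, and $\PP(|C|=\infty)\asymp\lambda-\lc$ as $\lambda\downarrow\lc$. At $\lambda=\lc$, we have $\E[1-e^{-h|C|}]\asymp h^{1/2}$ as $h\downarrow0$, and
\[
\lim_{n\to\infty}n\,\PP(\xi_n\ne\emptyset)=\frac2{AV}.
\]
\end{cor}

\begin{proof}
The first three statements, that is $\gamma=\beta=1$ and $\delta=2$, are consequences of the triangle condition \cite{AN,BA,NY93}. Van der Hofstad and Holmes \cite{HH} proved the last statement under three hypotheses. The first is $\PP(|C|\ge s)\le Cs^{-1/2}$, which follows from $\delta=2$. The second is $\PP(\xi_{j+n}\ne\emptyset\mid\xi_0,\dots,\xi_j)\le C|\xi_j|\,\PP(\xi_n\ne\emptyset)$, which holds by the Markov property. The third is Theorem~\ref{thm:rpt} at $\vec k=0$.
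\end{proof}

We do not treat the hypercubic lattice with $d=5$, for which our estimates do not close, nor the nearest-neighbour contact process. Unlike \cite{HSl,HSa08}, we give no rate of convergence in Theorem~\ref{thm:rpt}.

\subsection{Organization}

In Section~\ref{sec:outline} we reduce both theorems to Propositions~\ref{prop:bounds} and~\ref{prop:local}. The expansion is derived in Section~\ref{sec:exp}. Proposition~\ref{prop:bounds} is proved in Section~\ref{sec:bounds}, using random-walk integrals that are evaluated in Section~\ref{sec:rw}. Proposition~\ref{prop:local} is proved in Section~\ref{sec:sets}. We use the Harris and BK inequalities freely \cite{Gri}.

\section{Outline of the proof}\label{sec:outline}

\subsection{The main identity and estimates}

Let $J(x,n)=\lambda D(x)\ind{n=1}$. In Section~\ref{sec:exp} we construct functions $\Pi^{(N)}\ge0$ such that
\begin{equation}\label{lace}
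\tau=\delta+(J+\Pi)\star\tau,\qquad \Pi=\sum_{N\ge1}(-1)^N\Pi^{(N)}.
\end{equation}
Each $\Pi^{(N)}_n(x)$ is a polynomial in $\lambda$ and has the symmetries of the lattice. Thus $\htau=1/F$, where
\[
F(k,z)=1-\lambda z\hD(k)-\hPi(k,z).
\]
We write $w=1-z\hD(k)$ and
\[
P=\sum_{N,n,x}\Pi^{(N)}_n(x),\qquad m=\sum_{N,n,x}n\,\Pi^{(N)}_n(x),\qquad g=\frac1{\sigma^2}\sum_{N,n,x}|x|^2\,\Pi^{(N)}_n(x).
\]
Let $g_{\rm o}$ be the contribution to $g$ from odd $N$. Fix $K=1.2$ and $\bar g=0.32$. Our bootstrap hypothesis is
\begin{equation}\label{H}
\lambda\le1.017,\qquad \sup_{k,\,|z|=1}\lambda|w||\htau|\le K,\qquad g\le\bar g .
\end{equation}

\begin{prop}[Bounds on the coefficients]\label{prop:bounds}
Let $\lambda\in[1,\lc)$. If $\lambda=1$ or if \eqref{H} holds, then
\begin{equation}\label{out}
P\le0.0166,\qquad m\le0.103,\qquad g_{\rm o}\le0.102,\qquad g\le0.31 .
\end{equation}
Moreover, $g$ is finite and continuous on any subinterval of $[1,\lc)$ on which the first two inequalities in \eqref{H} hold.
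\end{prop}

Call a function $f$ of a subset of $\Z^d$ \emph{local} if it depends on finitely many sites and $f(\emptyset)=0$. Let $\E^S$ denote expectation for the process started from $\xi_0=S$. With the constants $A,v$ defined in \eqref{Av} below, set
\[
\varphi_k(x)=e^{ik\cdot x/\sqrt{v\sigma^2n}},\qquad e_t(k)=e^{-|k|^2t/2d}.
\]

\begin{prop}[Local functions]\label{prop:local}
Let $\lambda=\lc$. There are a function $c$ on finite subsets of $\Z^d$, with $c(\emptyset)=0$ and $c(\{0\})=1$, and a linear functional $\nu$ on local functions, with $\nu(\ind{0\in\cdot})=1$, such that the following holds. For all finite $S$, local $f$ and $k\in\R^d$,
\[
\sum_x\E^S[f(\xi_\ell-x)]\varphi_k(x)-A\,c(S)\,\nu(f)\,e_{\ell/n}(k)\longrightarrow0\qquad(\ell,n\to\infty).
\]
\end{prop}

\subsection{The bootstrap}

\begin{lemma}\label{lem:F}
If $\lambda\in[1,\lc)$ and \eqref{out} holds, then $\lambda\le1.0166$ and $|F|\ge(\lambda-0.164)|w|$ for $|z|=1$.
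\end{lemma}

\begin{proof}
Since $0<1/\chi=F(0,1)\le1-\lambda+P$, the bound on $\lambda$ is immediate. Next,
\begin{equation}\label{Fdec}
F(k,z)=\chi^{-1}+\lambda w+\hPi(0,1)-\hPi(k,z).
\end{equation}
As $\operatorname{Re}w\ge0$, this gives $|F|\ge\lambda|w|-2P$, which suffices when $|w|\ge0.2025$.

Suppose that $|w|<0.2025$. By parity, $F$ and $w$ are unchanged if we replace $z$ by $-z$ and shift $k$ by $\pi$, in all coordinates (hypercubic) or in any one coordinate (BCC). We may therefore assume that $\mu=\hD(k)\ge0$, and in the BCC case that $k\in[-\frac\pi2,\frac\pi2]^d$. Then
\[
|w|^2=(1-\mu)^2+\mu|1-z|^2,\qquad\text{so that}\quad\mu\ge0.7975 .
\]
We have $|\hPi(k,1)-\hPi(k,z)|\le m|1-z|$. The even $N$ contribute a nonnegative amount to $\hPi(0,1)-\hPi(k,1)$, which cannot decrease $|\chi^{-1}+\lambda w|$. For odd $N$, reflection symmetry lets us replace $e^{ik\cdot x}$ by $\prod_i\cos k_ix_i$, and
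\[
1-\prod_i\cos k_ix_i\le\sum_ix_i^2(1-\cos k_i).
\]
So the odd $N$ contribute at most $g_{\rm o}\frac{\sigma^2}d\sum_i(1-\cos k_i)$ in absolute value. In the hypercubic case this equals $g_{\rm o}(1-\mu)$. In the BCC case it is at most $g_{\rm o}\log(1/\mu)\le g_{\rm o}(1-\mu)/\sqrt\mu$. By the Cauchy--Schwarz inequality,
\[
\lambda|w|-|F|\le\frac{g_{\rm o}(1-\mu)+m\sqrt\mu\,|1-z|}{\sqrt\mu}\le\Big(\frac{0.102^2+0.103^2}{0.7975}\Big)^{1/2}|w|<0.164|w| .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:IR} assuming Proposition~\ref{prop:bounds}]
At $\lambda=1$ we have $\chi_2<1$. Since $\chi_n$ is submultiplicative and continuous in $\lambda$, it follows that $\lc>1$.

Let $\mathcal I$ be the set of $\lambda\in[1,\lc)$ that satisfy \eqref{H}. If $\lambda=1$ or $\lambda\in\mathcal I$, then Proposition~\ref{prop:bounds} and Lemma~\ref{lem:F} give \eqref{H} with the strictly smaller constants $1.0166$, $1.197$ and $0.31$. In particular $1\in\mathcal I$. Below $\lc$, the sequence $\chi_n$ decays exponentially, locally uniformly in $\lambda$. Hence the supremum in \eqref{H} is continuous in $\lambda$. Also $g$ is lower semicontinuous, so $\mathcal I$ is closed in $[1,\lc)$. It is open by the strict improvement and the last statement of Proposition~\ref{prop:bounds}. Therefore $\mathcal I=[1,\lc)$.

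By Fatou's lemma, \eqref{out} also holds at $\lc$. The bound on $m$ makes the series $\hPi$ converge uniformly in $\lambda\in[1,\lc]$. Thus $F$ is continuous up to $\lc$, and $F(0,1)=0$ there. The function $|w|^{-3}$ is integrable for $d\ge5$ (see Section~\ref{sec:rw}). By monotone and dominated convergence, the triangle function at $\lc$ is therefore the inverse Fourier transform of the integrable function $F^{-1}|F|^{-2}$. The Riemann--Lebesgue lemma gives the triangle condition.
\end{proof}

\subsection{The two-point function}

For the rest of Section~\ref{sec:outline}, let $\lambda=\lc$. Define
\begin{equation}\label{Av}
A=\Big(\lambda+\sum_{n,x}n\Pi_n(x)\Big)^{-1},\qquad v=A\Big(\lambda+\sigma^{-2}\sum_{n,x}|x|^2\Pi_n(x)\Big).
\end{equation}
Both are positive and finite by \eqref{out}. Let $\mathcal W$ be the Banach algebra of power series in $z$ with absolutely summable coefficients.

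\begin{lemma}\label{lem:2pt}
For small $k$, we have $\htau(k,z)=\Psi_k(z)/(1-\rho_kz)$. As $k\to0$, $1-\rho_k\sim v\sigma^2|k|^2/2d$ and $\Psi_k\to\Psi_0$ in $\mathcal W$, where $\Psi_0(1)=A$.
\end{lemma}

\begin{proof}
Write $F(k,z)=F(k,1)+(1-z)Q_k(z)$, where
\[
Q_k(z)=\lambda\hD(k)+\sum_n\hPi_n(k)(1+z+\dots+z^{n-1}).
\]
Since $m<\infty$, we have $Q_k\to Q_0$ in $\mathcal W$. Since $\|Q_0-\lambda\|\le m<\lambda$, the series $Q_0$ is invertible in $\mathcal W$. Also $Q_0(1)=1/A$. Put $\rho_k=1-AF(k,1)$. Its asymptotics follow from $g<\infty$ and symmetry. For small $k\neq0$,
\[
\frac{F(k,z)}{1-\rho_kz}=Q_k(z)+\frac{1-\rho_k}{1-\rho_kz}\big(Q_0(1)-zQ_k(z)\big).
\]
The fraction on the right has norm $1$, and its product with $1-z$ has norm $2(1-\rho_k)\to0$. The series $Q_0(1)-zQ_0(z)$ vanishes at $z=1$, so it is a limit in $\mathcal W$ of multiples of $1-z$. Hence the right side tends to $Q_0$, and we take $\Psi_k$ to be its inverse.
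\end{proof}

We will use the following elementary fact. If $\Theta_k\to\Theta_0$ in $\mathcal W$, then
\begin{equation}\label{coef}
[z^\ell]\,\frac{\Theta_k(z)}{1-\rho_kz}=\Theta_0(1)\rho_k^\ell+o(1)\qquad(\ell\to\infty,\ k\to0).
\end{equation}
It gives Theorem~\ref{thm:rpt} for $r=2$, and shows that $\chi_n\to A$.

\subsection{Induction in $r$}

We now prove Theorem~\ref{thm:rpt} assuming Propositions~\ref{prop:bounds} and~\ref{prop:local}. All times are at most a fixed multiple of $n$. For local $f$, let
\[
X^f_j(k)=\frac1n\sum_xf(\xi_j-x)\varphi_k(x),
\]
and write $X_j(k)$ when $f=\ind{0\in\cdot}$. We use the norm $\|Z\|=(n\E|Z|^2)^{1/2}$. Since $\chi_j$ is bounded, the tree-graph inequality \cite{AN} gives
\begin{equation}\label{tree}
n\,\E[X_j(0)^s]\le C_s\qquad(s=1,2,\dots).
\end{equation}

Let $G=\sum_{i\ge1}\tau_i*\tau_i$. We have $\tau_i\le(J\star\tau)_i$ for $i\ge1$. Parseval's identity, Theorem~\ref{thm:IR} and Section~\ref{sec:rw} then give
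\begin{equation}\label{G}
\sum_xG(x)^2\le K^4\int\frac{\hD^4}{(1-\hD^2)^2}\frac{d^dk}{(2\pi)^d}<0.18 .
\end{equation}
For $u\ne0$, the BK inequality bounds each of
\begin{equation}\label{pair}
\sum_x\PP(x,x+u\in\xi_\ell)\quad\text{and}\quad\sum_x\PP\big(\text{both $(0,0)$ and $(u,0)$ are connected to }(x,\ell)\big)
\end{equation}
by $\sum_{i=1}^\ell\chi_{\ell-i}(\tau_i*\tau_i)(u)$. This is at most $CG(u)$, and it tends to $AG(u)$ as $\ell\to\infty$.

\medskip\noindent\emph{The martingales.}
Given $\xi_{j-1}$, the indicators $\ind{x\in\xi_j}$ are independent, with means $q_{j,x}$ say. We reveal them one at a time, in order of $j$ and then in lexicographic order of $x$. Let $\E_{j,x}$ denote conditional expectation just before $(j,x)$ is revealed. Write $\nabla_xH(S)=H(S\cup\{x\})-H(S\setminus\{x\})$. For $j\le j'$, the Doob martingale of $X^f_{j'}(k)$ has at $(j,x)$ the increment
\[
\frac1n\big(\ind{x\in\xi_j}-q_{j,x}\big)\Gamma_{j,x},\qquad \Gamma_{j,x}=\E_{j,x}[\nabla_xH_{j'-j}(\xi_j)],
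\]
where $H_\ell(S)=\sum_y\E^S[f(\xi_\ell-y)]\varphi_k(y)$. We have $|\Gamma_{j,x}|\le C\sup_\ell\chi_\ell$. Let $\Lambda_R(x)$ be the cube of radius $R$ centred at $x$, and put
\[
\vartheta^R_{j,x}=\E_{j,x}\big[(\nabla_xc)(\xi_j\cap\Lambda_R(x))\big].
\]
Since $c(S)=\lim_\ell\E^S|\xi_\ell|/A$, the function $c$ is translation invariant and $0\le\vartheta^R_{j,x}\le1$.

\begin{lemma}\label{lem:incr}
There are $\varepsilon_R\to0$, depending on $f$, such that, uniformly in $j'$,
\[
\limsup_{n\to\infty}\frac1n\sum_{j\le j'}\sum_x\E\Big[q_{j,x}\big|\Gamma_{j,x}-A\nu(f)e_{(j'-j)/n}(k)\varphi_k(x)\vartheta^R_{j,x}\big|\Big]\le\varepsilon_R .
\]
\end{lemma}

\begin{proof}
Every local function is a linear combination of functions $\ind{\cdot\cap S'\ne\emptyset}$ with $S'$ finite, so we may take $f$ of this form. Then $\nabla_xH_\ell(S)$ is the sum over $y$ of $\varphi_k(y)$ times the probability that $x$ reaches $y+S'$ in time $\ell$ and $S\setminus\{x\}$ does not.

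If both $x$ and $x'$ reach $y+S'$, then they reach a common point of it, or they reach two points of it disjointly. So for $\ell\ge1$, by \eqref{pair} and the BK inequality, replacing $S$ by $S\cap\Lambda_R(x)$ changes $\nabla_xH_\ell(S)$ by at most
\[
C\sum_{x'\in S\setminus\Lambda_R(x)}G'(x'-x),\qquad\text{where } G'(u)=\sum_{b,b'\in S'}G(u+b-b').
\]
Take $S=\xi_j$, multiply by $q_{j,x}$, sum over $x$ and take expectations. In the expectation, $q_{j,x}$ may be replaced by $\ind{x\in\xi_j}$. By \eqref{pair}, the result is at most $\varepsilon_R=C\sum_{u\notin\Lambda_R(0)}G'(u)G(u)$, which tends to $0$ by \eqref{G}.

Up to translation there are finitely many subsets of $\Lambda_R(x)$. Proposition~\ref{prop:local} therefore applies to all of them, with an error that vanishes as $\ell=j'-j$ and $n$ tend to infinity. Finally, $\sum_x\E q_{j,x}=\chi_j$ is bounded, so the terms with $j'-j\le\sqrt n$ are negligible.
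\end{proof}

Martingale increments are orthogonal and bounded by $C/n$, and the means of the variables $X^f_j(k)$ are $O(1/n)$. Letting $n\to\infty$ and then $R\to\infty$ in Lemma~\ref{lem:incr}, we obtain, uniformly in $j\le j'$,
\begin{equation}\label{LLN}
\big\|X^f_j(k)-\nu(f)X_j(k)\big\|\to0,\qquad \big\|\E[X_{j'}(k)\mid\xi_j]-e_{(j'-j)/n}(k)X_j(k)\big\|\to0 .
\end{equation}
Indeed, in each difference the main terms of the increments cancel.

\medskip\noindent\emph{The vertex factor.}
By translation invariance there is a local function $f_R$ such that
\[
\E\big[q_{j,x}(1-q_{j,x})(\vartheta^R_{j,x})^2\,\big|\,\xi_{j-1}\big]=f_R(\xi_{j-1}-x).
\]
Proposition~\ref{prop:local} gives $\sum_x\E f_R(\xi_{j-1}-x)\to A\nu(f_R)$ as $j\to\infty$, so $\nu(f_R)\le1$. By \eqref{pair}, we have $\nabla_xc(S)\ge1-\sum_{x'\in S\setminus\{x\}}G(x'-x)$. Hence, by \eqref{pair} and \eqref{G},
\[
\liminf_{j\to\infty}\sum_x\E[q_{j,x}\vartheta^R_{j,x}]\ge A\Big(1-\sum_uG(u)^2\Big)\ge0.8A .
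\]
Since $1-q_{j,x}\ge(1-p)^\Omega$, the Cauchy--Schwarz inequality gives $\nu(f_R)\ge0.64(1-p)^\Omega$. We fix a sequence $R\to\infty$ along which $\nu(f_R)$ converges, and call the limit $V$. Then $0<V\le1$.

\medskip\noindent\emph{The induction.}
We show by induction on $l=r-1$ that, if $j_i/n\to t_i>0$ for each $i$, then
\begin{equation}\label{aim}
n\,\E\prod_{i=1}^lX_{j_i}(k_i)\longrightarrow\mathfrak m_l\big((t_i,k_i)_{i\le l}\big):=A(A^2V)^{l-1}\hat M^{(l)}_{\vec t}(\vec k).
\end{equation}
This is Theorem~\ref{thm:rpt}. The case $l=1$ follows from \eqref{coef}.

Let $l\ge2$, and let $Z_i$ be the Doob martingale of $X_{j_i}(k_i)$. Write $\Delta Z_i$ for its increment at $(j,x)$ and $Z_i^-$ for its value just before. Telescoping the product gives
\begin{equation}\label{tele}
n\,\E\prod_iX_{j_i}(k_i)=O(n^{1-l})+n\sum_{j,x}\sum_{|I|\ge2}\E\Big[\prod_{i\in I}\Delta Z_i\prod_{i\notin I}Z_i^-\Big].
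\end{equation}
We have $\sum_xq_{j,x}\le\lambda nX_{j-1}(0)$. By Doob's inequality, $\max|Z_i|$ satisfies \eqref{tree} for $s\ge2$. H\"older's inequality then shows that the terms with $|I|\ge3$ sum to $O(1/n)$. The terms with $I=\{a,b\}$ sum to
\[
\frac1n\sum_{j\le j_a\wedge j_b}n\,\E\Big[\frac1n\sum_xq_{j,x}(1-q_{j,x})\Gamma^a_{j,x}\Gamma^b_{j,x}\prod_{i\ne a,b}Z_i^-\Big].
\]
We make four replacements in this expression. Each error is bounded by the Cauchy--Schwarz inequality and the moment bounds just stated.
\begin{enumerate}
\item Replace $\Gamma^a$ and $\Gamma^b$ as in Lemma~\ref{lem:incr}. The cost is $O(\varepsilon_R^{1/2})+o(1)$.
\item Replace $Z_i^-$ by the value of $Z_i$ at the end of generation $j-1$. The maximal change of $Z_i$ within one generation has norm $O(n^{-1/2})$, so the cost is $o(1)$.
\item Condition on the first $j-1$ generations. The normalized sum over $x$ becomes
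\[
A^2e_{(j_a-j)/n}(k_a)\,e_{(j_b-j)/n}(k_b)\,X^{f_R}_{j-1}(k_a+k_b).
\]
Replace $X^{f_R}_{j-1}$ by $\nu(f_R)X_{j-1}$, using \eqref{LLN}, or Proposition~\ref{prop:local} if $l=2$.
\item For $i\neq a,b$ with $j_i\ge j$, replace $Z_i$ by $e_{(j_i-j)/n}(k_i)X_{j-1}(k_i)$, using \eqref{LLN}. If $j_i<j$, then $Z_i$ already equals $X_{j_i}(k_i)$.
\end{enumerate}
What remains is an average over $j$ of moments with $l-1$ factors. We apply the induction hypothesis and dominated convergence, and then let $R\to\infty$. This shows that \eqref{tele} converges to
\[
A^2V\sum_{a<b}\int_0^{t_a\wedge t_b}ds\prod_{i=1}^le_{(t_i-s)^+}(k_i)\;\mathfrak m_{l-1}\big((s,k_a+k_b),(s\wedge t_i,k_i)_{i\ne a,b}\big).
\]
By \eqref{SBM}, $\hat M^{(l)}$ is a sum over binary trees with $l$ labelled leaves, integrated over the branching times. The latest branching, at time $s$ say, joins two leaves $a$ and $b$. Decomposing according to $s,a,b$ shows that the last display equals $\mathfrak m_l$. This proves \eqref{aim}.\qed

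\section{Expansion for the two-point function}\label{sec:exp}

Give the bonds independent uniform labels in $[0,1]$, independent of their occupation status. Let $\gamma=(\gamma_0,\dots,\gamma_n)$ be an oriented path and let $0\le s<t\le n$. A \emph{bypass} of $\gamma$ over $st$ is an occupied path from $\gamma_s$ to $\gamma_t$ that meets $\gamma$ only at its endpoints, and whose first bond has a smaller label than $(\gamma_s,\gamma_{s+1})$. Let $U_{st}$ be the indicator that such a bypass exists. It vanishes if $t=s+1$, and it does not depend on the status of the bonds of $\gamma$.

Among the occupied paths between two given points, exactly one has no bypass, namely the one whose sequence of labels is lexicographically least. Hence
\begin{equation}\label{rep}
\tau_n(x)=\sum_{\gamma:(0,0)\to(x,n)}p^n\,\E\,\mathcal K[0,n],\qquad\mathcal K[a,b]=\prod_{a\le s<t\le b}(1-U_{st}).
\end{equation}

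We now apply the algebra of laces \cite{BS}, \cite[Chapter~3]{Sla}. Expand $\mathcal K[0,n]$ as a sum over graphs with edges $st$. Call a graph on $[0,j]$ connected if the open intervals $(s,t)$ of its edges cover $(0,j)$. Let $\mathcal J[0,j]$ be the sum of $\prod(-U_{st})$ over connected graphs. Then
\begin{equation}\label{KJ}
\mathcal K[0,n]=\mathcal K[1,n]+\sum_{j=2}^n\mathcal J[0,j]\,\mathcal K[j,n],\qquad \mathcal J[0,j]=\sum_{N\ge1}(-1)^N\mathcal J^{(N)}[0,j],
\end{equation}
where
\[
\mathcal J^{(N)}[0,j]=\sum_{L}\prod_{st\in L}U_{st}\prod_{st\in\mathcal C(L)}(1-U_{st}).
\]
Here $L=\{s_1t_1,\dots,s_Nt_N\}$ runs over the laces with $N$ edges on $[0,j]$, and $\mathcal C(L)$ is the set of edges compatible with $L$. For $N=1$, the only lace is $\{0j\}$, and all other edges are compatible with it. For $N\ge2$, a lace satisfies
\[
0=s_1<s_2<t_1\le s_3<t_2\le\dots\le s_N<t_{N-1}<t_N=j .
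\]
These times divide $[0,j]$ into $2N-1$ subintervals, and every edge contained in one of the subintervals belongs to $\mathcal C(L)$.

Variables attached to time intervals with disjoint interiors are independent. Substituting \eqref{KJ} into \eqref{rep} therefore gives \eqref{lace}, with
\[
\Pi^{(N)}_j(x)=\sum_{\gamma:(0,0)\to(x,j)}p^j\,\E\,\mathcal J^{(N)}[0,j].
\]

Let $\tau_+$ be the restriction of $\tau$ to positive times. The Markov property and a union bound give $\tau_{i+j}\le\tau_i*\tau_j$. We will use this in the forms
\begin{equation}\label{sub}
\tau_+\le J\star\tau,\qquad n\tau_n\le(\tau\star J\star\tau)_n .
\end{equation}

\begin{lemma}[Diagrammatic bounds]\label{lem:diag}
Let $D_2(e,e')=D(e)D(e')\ind{e\ne e'}$. Then
\begin{equation}\label{diag1}
\Pi^{(1)}_n(x)\le\frac{\lambda^4}2\sum_{e,e',f,f'}D_2(e,e')D_2(f,f')\,\tau_{n-2}(x-e-f)\,\tau_{n-2}(x-e'-f').
\end{equation}
For $N\ge2$,
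\begin{equation}\label{diagN}
\Pi^{(N)}(\bx)\le\sum\ \prod_{i=1}^N\Big[\tfrac12\,\tau(\bu_i)\,(J\star J\star\tau)(\bv_{i-1}+\bu_i+\bv_i)\Big]\prod_{i=1}^{N-1}\tau_+(\bv_i).
\end{equation}
The sum is over $\bu_1,\dots,\bu_N,\bv_1,\dots,\bv_{N-1}$ with total $\bx$, where $\bu_1$ and $\bu_N$ have positive times and $\bv_0=\bv_N=0$.
\end{lemma}

\begin{proof}
Fix $\gamma$. Each $U_{st}$ is increasing in the occupation variables, increasing in the labels of the bonds of $\gamma$, and decreasing in all other labels. So the Harris inequality applies to these variables jointly.

For $N=1$, we obtain $\E\mathcal J^{(1)}[0,n]\le\E U_{0n}\,\E\mathcal K[1,n-1]$. Let $e$ and $f$ be the first and last steps of $\gamma$. A bypass has a first step $e'\ne e$ and a last step $f'\ne f$. The label condition has probability $1/2$. A union bound over $e',f'$, followed by \eqref{rep} for the middle part of $\gamma$, gives \eqref{diag1}.

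Let $N\ge2$, and suppose that the summand for $L$ equals $1$. Choose a bypass over each $s_it_i$. If the bypasses over $s_it_i$ and $s_{i+1}t_{i+1}$ had a common vertex off $\gamma$, we could follow the second up to that vertex and the first afterwards. This would be a bypass over $s_{i+1}t_i$, which is a compatible edge. So they have no such vertex, and the $N$ bypasses are bond-disjoint.

The summand is thus at most the indicator that disjoint bypasses exist, multiplied by the product of the $\mathcal K$'s over the subintervals. By the Harris inequality, its expectation is at most the product of the expectations of these two factors. For the first factor, apply the BK inequality conditionally on the labels. The vertices $\gamma_{s_i}$ are distinct, so their labels are independent, and we obtain $\prod_i\E U_{s_it_i}$. Moreover, by \eqref{sub},
\[
\E U_{st}\le\tfrac12(J\star J\star\tau)(\gamma_t-\gamma_s).
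\]
The second factor factorizes over the subintervals. By \eqref{rep}, summing over $\gamma$ on a subinterval produces $\tau$. Writing $\bv_i=\gamma_{t_i}-\gamma_{s_{i+1}}$, and $\bu_i$ for the remaining displacements, gives \eqref{diagN}.
\end{proof}

The diagram \eqref{diagN} is a ladder. Its $i$th loop consists of the $i$th square bracket and the adjacent rungs $\bv_{i-1}$ and $\bv_i$.

\section{Bounds on $\Pi^{(N)}$}\label{sec:bounds}

In this section we prove Proposition~\ref{prop:bounds}. We assume \eqref{H}, and return to $\lambda=1$ at the end. The symbol $\int$ denotes the normalized integral over $k\in[-\pi,\pi]^d$ and $|z|=1$. Set
\[
y=\hD(k)^2,\qquad\omega^2=\frac{\sigma^4}{d^2}\sum_i\sin^2k_i,\qquad\zeta=y-\eta .
\]
Here $\eta=1/\Omega$ in the hypercubic case. In the BCC case we discard the indicator in $D_2$ and take $\eta=0$.

On both lattices $\Delta\hD=-\sigma^2\hD$. By symmetry and $|\sin k_ix_i|\le|x_i||\sin k_i|$, we have $|\nabla\hD|\le\omega$ and $|\nabla\hPi|\le g\omega$. Since $\lambda\ge1$, it follows that
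\begin{equation}\label{derivs}
|\htau|\le\frac K{\lambda|w|},\qquad|\nabla F|\le\lambda(1+\bar g)\omega,\qquad|\Delta F|\le\lambda\sigma^2(|\hD|+\bar g).
\end{equation}

\begin{lemma}[Random-walk integrals]\label{lem:rw}
Under \eqref{dims}, the following integrals are bounded above as shown.
\[
\begin{array}{l|cc}
&\text{\rm hypercubic}&\text{\rm BCC}\\\hline
a_0=\int\zeta^2&0.01216&0.00742\\
a_1=\int\zeta^2y|w|^{-2}&0.0099&0.0083\\
a_2=\int\zeta^2y|w|^{-3}&0.0470&0.0688\\
a_3=\sigma^{-2}\int\zeta^2\omega^2|w|^{-4}&0.0167&0.0306\\
a_4=\int y^2|w|^{-2}&0.0338&0.0157\\
a_5=\int y|w|^{-3}&0.2261&0.1380\\
a_6=\int y^2|w|^{-3}&0.0998&0.0868\\
a_7=\sigma^{-2}\int y\omega^2|w|^{-4}&0.0428&0.0475
\end{array}
\]
\end{lemma}

The lemma is proved in Section~\ref{sec:rw}.

\subsection{The one-loop diagram}

The transform of $D_2$ is
\[
\hD_2(k,k')=\sum_{e,e'}D_2(e,e')e^{ik\cdot e-ik'\cdot e'}=\hD(k)\hD(k')-\eta\hD(k-k'),
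\]
and $\hD_2(k,k)=\zeta$. The sum of the right side of \eqref{diag1} over $n$ and $x$ is thus $\frac{\lambda^4}2\int\zeta^2|\htau|^2$. In this sum we separate the term $n=2$, and for $n\ge3$ we bound both lines by $J\star\tau$. This gives
\begin{equation}\label{P1}
\sum_{n,x}\Pi^{(1)}_n(x)\le\frac{\lambda^4}2\int\zeta^2|\htau|^2\le P_1:=\frac{\lambda^4}2(a_0+K^2a_1).
\end{equation}
Next write $n=2+(n-2)$. For the second part, apply the second bound in \eqref{sub} to one line and the first bound to the other line. Then
\begin{equation}\label{m1}
\sum_{n,x}n\,\Pi^{(1)}_n(x)\le m_1:=2P_1+\frac{\lambda^3K^3}2a_2 .
\end{equation}

For the spatial moment, write $|x|^2$ as the inner product of the total displacements along the two sides of the loop. The right side of \eqref{diag1}, summed against $|x|^2$, then equals
\[
\frac{\lambda^4}2\int\nabla_k\cdot\nabla_{k'}\Big[\hD_2(k,k')^2\,\htau(k,z)\,\overline{\htau(k',z)}\Big]_{k'=k}.
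\]
At $k'=k$ we have $\nabla_k\hD_2=\nabla_{k'}\hD_2=\hD\nabla\hD$ and $\nabla_k\cdot\nabla_{k'}\hD_2=|\nabla\hD|^2-\eta\sigma^2$. So the integrand is
\[
2\big[y|\nabla\hD|^2+\zeta(|\nabla\hD|^2-\eta\sigma^2)\big]|\htau|^2+2\zeta\hD\,\nabla\hD\cdot\nabla|\htau|^2+\zeta^2|\nabla\htau|^2 .
\]
We integrate the middle term by parts, using $\nabla\cdot(\zeta\hD\nabla\hD)=(2y+\zeta)|\nabla\hD|^2-\sigma^2y\zeta$. The integrand becomes
\[
2\big[\sigma^2\zeta^2-y|\nabla\hD|^2\big]|\htau|^2+\zeta^2|\nabla\htau|^2 .
\]
We drop the negative term and use $|\nabla\htau|=|\nabla F||\htau|^2$. By \eqref{derivs} and \eqref{P1},
\begin{equation}\label{g1}
\sigma^{-2}\sum_{n,x}|x|^2\Pi^{(1)}_n(x)\le g_1:=2P_1+\frac{\lambda^2K^4}2(1+\bar g)^2a_3 .
\end{equation}

\subsection{The higher-order diagrams}

\emph{Triangles and bubbles.} Consider the triangle
\[
T(\bv)=\tfrac12\sum_{\bu,\bv'}\tau(\bu)\tau_+(\bv')(J\star J\star\tau)(\bv+\bu+\bv'),
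\]
where $\tau_+(\bv)>0$. We distinguish two cases.
\begin{itemize}
\item If $\bv$ has time at least $2$, then the last line has duration at least $3$, so it is bounded by $J^{\star3}\star\tau$. Together with $\tau_+\le J\star\tau$, this gives $T(\bv)\le\frac12\int|\hat J|^4|\htau|^3$.
\item If $\bv$ has time $1$, then $\bv=(e,1)$ with $e\in\cN$. The lattice symmetries act transitively on $\cN$, so $T(\bv)$ equals its average over $e$. Averaging produces a factor $\hD$, and $T(\bv)\le\frac12\int|\hD||\hat J|^3|\htau|^3$.
\end{itemize}
The closed triangle, in which $\bv=0$ and $\bu$ has positive time, is also at most $\frac12\int|\hat J|^4|\htau|^3$. The same two cases apply to the bubble $\frac12\sum_{\bu}\tau_+(\bu)(J\star J\star\tau)(\bv+\bu)$. All these triangles and bubbles are therefore bounded, respectively, by
\begin{equation}\label{TB}
T:=\frac{\lambda K^3}2a_6,\qquad B:=\frac{\lambda^2K^2}2a_4 .
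\end{equation}

To sum \eqref{diagN}, we choose a root loop $i$. We sum its bracket over $\bu_i$, and take the supremum over the offset $\bv_{i-1}+\bv_i$. We then move outwards from the root, summing each other bracket over its own $\bu$ and over the rung on the side of the root. Each of these $N-1$ sums is at most $T$. Taking $i=1$ gives
\begin{equation}\label{PN}
\sum_{\bx}\Pi^{(N)}(\bx)\le BT^{N-1}.
\end{equation}

\medskip\noindent\emph{Weighted diagrams.} One side of the ladder consists of $\bu_1$, the second bypass, $\bu_3$, the fourth bypass, and so on. It runs from $0$ to $\bx$. It contains exactly one $\tau$-line from each bracket, together with $2\lfloor N/2\rfloor\le N$ steps $J$.

We distribute the weights $n$ and $|x|$ along this side. A step has duration $1$ and length $\sigma$, and its contribution is estimated by \eqref{PN}. When the weight is on the $\tau$-line in bracket $i$, we take $i$ as the root. The root bracket then consists of two steps, one plain line and one weighted line. With the temporal weight, \eqref{sub} and the Cauchy--Schwarz inequality bound it by
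\[
\tfrac12\int|\hat J|^3|\htau|^3\le Y:=\frac{K^3}2\sqrt{a_5a_6}\,.
\]
For the squared spatial weight we use $|\Delta\htau|\le|\Delta F||\htau|^2+2|\nabla F|^2|\htau|^3$ and \eqref{derivs}. After division by $\sigma^2$, the root bracket is at most
\[
\frac1{2\sigma^2}\int|\hat J|^2|\htau||\Delta\htau|\le W:=Y+\frac{\bar gK^3}2a_5+(1+\bar g)^2K^4a_7 .
\]
Summing the temporal weights, and applying Minkowski's inequality to the spatial ones, we obtain
\begin{equation}\label{wN}
\sum_{n,x}n\,\Pi^{(N)}_n(x)\le N(B+Y)T^{N-1},\qquad\sigma^{-2}\sum_{n,x}|x|^2\Pi^{(N)}_n(x)\le N^2\big(\sqrt B+\sqrt W\big)^2T^{N-1}.
\end{equation}

\subsection{Proof of Proposition~\ref{prop:bounds}}

Let $\phi(T)=\sum_{N\ge1}N^2T^{N-1}=(1+T)/(1-T)^3$. Summing over $N$ gives
\begin{align*}
P&\le P_1+\frac{BT}{1-T},& g&\le g_1+\big(\sqrt B+\sqrt W\big)^2\big(\phi(T)-1\big),\\
m&\le m_1+(B+Y)\Big(\frac1{(1-T)^2}-1\Big),& g_{\rm o}&\le g_1+\big(\sqrt B+\sqrt W\big)^2\Big(\frac{\phi(T)+\phi(-T)}2-1\Big).
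\end{align*}
We insert $\lambda\le1.017$, $K=1.2$, $\bar g=0.32$ and Lemma~\ref{lem:rw}. Rounding upwards, we find:
\[
\begin{array}{l|ccccccc}
&P_1&m_1&g_1&T&B&Y&W\\\hline
\text{hypercubic}&0.01414&0.0710&0.0595&0.0877&0.0252&0.1299&0.3471\\
\text{BCC}&0.01037&0.0833&0.0780&0.0763&0.0117&0.0947&0.3044
\end{array}
\]
\[
\begin{array}{l|cccc}
&P&m&g_{\rm o}&g\\\hline
\text{hypercubic}&0.0166&0.1023&0.0992&0.302\\
\text{BCC}&0.0114&0.1017&0.1013&0.238
\end{array}
\]
This proves \eqref{out} under \eqref{H}.

If $\lambda=1$, then $\tau\le\sum_nJ^{\star n}$. The right sides of \eqref{diag1} and \eqref{diagN} are increasing in $\tau$, so we may replace $\tau$ in them by $\sum_ns^nJ^{\star n}$ and let $s\uparrow1$ at the end. This function satisfies \eqref{sub}, and its transform is $1/(1-sz\hD)$. Since $|1-sz\hD|\ge\sqrt s\,|w|$, it also satisfies \eqref{derivs} for $s$ near $1$, with $F=1-sz\hD$. The above estimates therefore apply unchanged.

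Finally, the bound $T\le0.0877$ uses only the first two inequalities in \eqref{H}. Below $\lc$, the weighted root bracket is locally bounded in $\lambda$, because $\chi_n$ decays exponentially. The series defining $g$ then converges locally uniformly, so $g$ is continuous.\qed

\section{Bounds on the random-walk integrals}\label{sec:rw}

In this section we prove Lemma~\ref{lem:rw}. Let $\kappa=4/\pi-1$. Averaging over $z$ gives
\begin{equation}\label{zav}
\oint|w|^{-2}=\frac1{1-y},\qquad\oint|w|^{-3}\le\frac{1+\kappa y}{(1-y)^2},\qquad\oint|w|^{-4}=\frac{1+y}{(1-y)^3}=\sum_{j\ge0}(j+1)^2y^j .
\end{equation}
To see the middle bound, note that the average equals
\[
{}_2F_1(\tfrac32,\tfrac32;1;y)=(1-y)^{-2}\,{}_2F_1(-\tfrac12,-\tfrac12;1;y).
\]
The last series has nonnegative coefficients, constant term $1$, and value $4/\pi$ at $y=1$.

Let $u_n=\int y^n=D^{*2n}(0)$, and put
\[
I_s=\int\frac{y^s}{1-y}=\sum_{n\ge s}u_n,\qquad I_s'=\int\frac{y^s}{(1-y)^2}=\sum_{n\ge s}(n-s+1)u_n .
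\]
Then $I_0=1+I_1$ and $I_0'=I_0+I_1'$. On the two lattices,
\[
u_n=\frac{\binom{2n}n}{(2d)^{2n}}\sum_{n_1+\dots+n_d=n}\binom n{n_1,\dots,n_d}^2\quad\text{(hypercubic)},\qquad u_n=\Big(4^{-n}\binom{2n}n\Big)^d\quad\text{(BCC)}.
\]
In both cases $u_n$ decreases with $d$. In the hypercubic case this follows from Jensen's inequality, since $\hD$ is an average of $d$ i.i.d.\ variables.

\medskip\noindent\emph{The tails.} On both lattices,
\begin{equation}\label{grad}
|\nabla\hD|^2\le\frac{\sigma^2}d(1-y),\qquad\int|\nabla\hD|^2y^n=\frac{\sigma^2u_{n+1}}{2n+1}.
\end{equation}
In the hypercubic case, the inequality is the Cauchy--Schwarz inequality. In the BCC case, consider independent events with probabilities $\sin^2k_i$. Then $|\nabla\hD|^2$ is the probability that exactly one of them occurs, and $1-y$ is the probability that at least one occurs. The identity follows by integration by parts. Combining the two statements gives
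\begin{equation}\label{rec}
u_{n+1}\le\frac{2n+1}{2n+1+d}\,u_n .
\end{equation}
Gauss's summation formula then yields, for $d\ge5$,
\begin{equation}\label{tail}
I_s\le\frac{2s+d-1}{d-2}\,u_s,\qquad I_s'\le\frac{(2s+d-1)(2s+d-3)}{(d-2)(d-4)}\,u_s .
\end{equation}
In particular, $|w|^{-3}$ is integrable.

\medskip\noindent\emph{The lowest dimensions.} For the hypercubic lattice with $d=6$, the sums of squared multinomial coefficients for $n=1,\dots,10$ are
\[
\begin{gathered}
6,\quad66,\quad996,\quad18306,\quad384156,\quad8848236,\quad218040696,\\
5651108226,\quad152254667436,\quad4229523740916 .
\end{gathered}
\]
We use the exact $u_n$ for $n\le10$. For $n>10$ we use the majorant given by equality in \eqref{rec}, which amounts to \eqref{tail} with $s=10$. The resulting majorants of $I_s$ and $I_s'$ are, to within $10^{-5}$:
\[
\begin{array}{l|cccc}
&s=1&s=2&s=3&s=4\\\hline
\text{hypercubic, }d=6:\ I_s&0.11709&0.03376&0.01466&0.00799\\
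\text{hypercubic, }d=6:\ I'_s&0.20263&0.08554&0.05178&0.03712\\
\text{BCC, }d=5:\ I_s&0.04693&0.01568&0.00827&0.00529\\
\text{BCC, }d=5:\ I'_s&0.11841&0.07147&0.05579&0.04752
\end{array}
\]
Write $\tilde I_s=I_{s+2}-2\eta I_{s+1}+\eta^2I_s$, and define $\tilde I'_s$ in the same way. By \eqref{zav},
\begin{gather*}
a_0=u_2-2\eta u_1+\eta^2,\qquad a_1=\tilde I_1,\qquad a_2\le\tilde I'_1+\kappa\tilde I'_2,\\
a_4=I_2,\qquad a_5\le I_1'+\kappa I_2',\qquad a_6\le I_2'+\kappa I_3'.
\end{gather*}
In the hypercubic case $\omega=|\nabla\hD|$ and $\sigma=1$. The two statements in \eqref{grad} therefore give
\[
a_3\le\frac{\tilde I_0'+\tilde I_1'}d,\qquad a_7=\sum_{n\ge1}\frac{n^2u_{n+1}}{2n+1}\le\frac{I_2'}2 .
\]
In the BCC case $\sigma^{-2}\int\omega^2y^n=u_n/(2n+2)$, so that
\[
a_3=\sum_{n\ge2}\frac{(n-1)^2u_n}{2n+2}\le\frac{I_2'}2-\frac{I_2}3,\qquad a_7=\sum_{n\ge1}\frac{n^2u_n}{2n+2}\le\frac{I_1'}2-\frac{I_1}4 .
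\]
In each of these expressions, the total coefficient of every $u_n$ with $n>10$ is nonnegative. We may therefore substitute the majorants. This gives the table in Lemma~\ref{lem:rw} for the two lowest dimensions.

\medskip\noindent\emph{Higher dimensions.} For the BCC lattice, all our bounds are combinations of the $u_n$ with nonnegative coefficients, so they decrease with $d$. The same is true of $a_4,\dots,a_7$ for the hypercubic lattice, where $a_0=(2\Omega-3)/\Omega^3$ also decreases.

It remains to bound $a_1,a_2,a_3$ for the hypercubic lattice with $d\ge7$. Since $\eta=u_1$ and $u_1u_n\le u_{n+1}$, we have $\int\zeta^2y^n\le u_{n+2}$. Thus $\tilde I_s\le I_{s+2}$ and $\tilde I_s'\le I'_{s+2}$. For $d=7$,
\[
u_2\le0.01422,\qquad u_3\le0.00437,\qquad u_4\le0.00175 .
\]
By \eqref{tail} with $s=4$, we get $I_3\le0.0093$, $I_4'\le0.0197$, $I_3'\le0.029$ and $I_2'\le0.053$. These bounds persist for $d>7$. Hence $a_1\le0.0093$, $a_2\le0.035$ and $a_3\le0.012$, which are smaller than the entries for $d=6$.\qed

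\section{Expansion for connections between finite sets}\label{sec:sets}

In this section we prove Proposition~\ref{prop:local}. By linearity we may take $f=\ind{\cdot\cap S'\ne\emptyset}$, with $S$ and $S'$ finite and nonempty. We must then estimate the probability $\tau^{S,S'}_\ell(x)$ that $S\times\{0\}$ is connected to $(x+S')\times\{\ell\}$.

Add a source at time $-1$, joined to each point of $S\times\{0\}$. Add a sink at time $\ell+1$, joined from each point of $(x+S')\times\{\ell\}$. The new bonds are always occupied, and they receive independent labels. The representation \eqref{rep} holds for the connection from the source to the sink, with $\mathcal K[-1,\ell+1]$ in place of $\mathcal K[0,n]$.

Expand $\mathcal K[-1,\ell+1]$ into graphs. Call an integer in $[0,\ell]$ a cut time of a graph if it lies in none of the open intervals $(s,t)$ of its edges. If the graph has a cut time, we split it at the first and last cut times. Between these times the graph is arbitrary, and resummation gives $\tau$. Therefore
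\begin{equation}\label{sets}
\tau^{S,S'}=\Pi^S_{\rm in}\star\tau\star\Pi^{S'}_{\rm out}+\Pi^{S,S'} .
\end{equation}
Here $\Pi^S_{\rm in}$ collects the part before the first cut time, and depends only on $S$. Similarly, $\Pi^{S'}_{\rm out}$ collects the part after the last cut time, and depends only on $S'$. The graphs with no cut time give $\Pi^{S,S'}$. If $S=\{0\}$, then no bypass leaves the source, so $\Pi^S_{\rm in}=\delta$. Likewise $\Pi^{\{0\}}_{\rm out}=\delta$.

Each of the three coefficients is a sum over connected graphs, apart from the trivial term in which time $0$ or time $\ell$ is a cut time. The proof of Lemma~\ref{lem:diag} applies to them. The only change is that, in the first or last loop, the lines begin with a step into $S$ or end with a step from $x+S'$.

Such a loop is bounded by a constant, depending on $S$ and $S'$, times $\int(|F|^{-2}+|F|^{-3})<\infty$. Every other loop contributes at most $T\le0.0877$, since this bound extends to $\lc$ by monotone convergence. The term with $N$ loops thus has total mass at most $C_{S,S'}\,0.0877^N$. It follows that all three coefficients are absolutely summable over space-time.

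In particular, $\hPi^{S,S'}_\ell(k)\to0$ as $\ell\to\infty$, uniformly in $k$. Also, the transforms of $\Pi^S_{\rm in}$ and $\Pi^{S'}_{\rm out}$ are continuous functions of $k$ with values in $\mathcal W$. We apply Lemma~\ref{lem:2pt} and \eqref{coef} to \eqref{sets}, at the wave vector $k/\sqrt{v\sigma^2n}$. There the $\ell$th power of $\rho$ equals $e_{\ell/n}(k)+o(1)$, uniformly in $\ell$. This proves Proposition~\ref{prop:local}, with
\[
c(S)=\hPi^S_{\rm in}(0,1),\qquad\nu(\ind{\cdot\cap S'\ne\emptyset})=\hPi^{S'}_{\rm out}(0,1),
\]
and completes the proof of Theorem~\ref{thm:rpt}.\qed

\end{document}
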